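\documentclass{article}

\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{rems}{Remarks}

\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\supp}{supp}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title{The degenerate Monge--Amp\`ere equation in three dimensions:\\ failure of smooth local solvability via local coercivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Convex solutions of $\det D^2u=k$ are considered near the origin of $\RR^3$, with $k$ smooth and non-negative. By the work of Lin and of Hong and Zuily, such equations have local solutions of any prescribed finite regularity, on neighbourhoods that depend on this regularity. We show that this cannot be improved to $C^\infty$: for a suitable $k$, no neighbourhood of the origin carries a smooth convex solution. A localized form of the coercivity inequality of Buffoni and S\'er\'e gives a priori estimates of all orders for smooth solutions, and these estimates are incompatible with a scaling limit. The obstruction is first established for a simpler problem in a box.

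\smallskip\noindent
{\em Mathematics subject classification (AMS, 2020):} 35J96, 35J70, 35A01, 35B45, 35B65.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{On the degenerate Monge--Amp\`ere equation in dimension $3$}

In \cite{BuSe}, Buffoni and S\'er\'e used Kato's theory of locally coercive problems \cite{Kato} to solve nonlinear equations that are elliptic in one direction only. Their main tool is an inequality in the manner of Kohn and Nirenberg \cite{KoNi}. The equation is differentiated many times in the degenerate directions and tested against the same derivative of the unknown. The symmetry of the linearized operator reduces the commutators to terms of order zero, and Poincar\'e's inequality in the elliptic direction absorbs these under a smallness condition. That condition depends on the number of derivatives. We use a localized form of this inequality to find out what happens at higher orders for the equation
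\begin{equation}\label{eq:MA}
\det D^2u=k(x),\qquad D^2u\geq 0,
\end{equation}
where $k\geq0$ is of class $C^\infty$ near the origin of $\RR^d$. No boundary condition is imposed, and the question is whether a $C^\infty$ solution exists near the origin.

If $k(0)>0$, the equation is elliptic and the answer is classical. When $k(0)=0$, Lin \cite{Lin} (for $d=2$) and Hong and Zuily \cite{HoZu} (for every $d$) obtained for each $m$ a local solution of class $C^m$, on a neighbourhood depending on $m$. Hong and Zuily also obtained $C^\infty$ solutions under additional hypotheses on the zeros of $k$, for example when $k$ vanishes to finite order. As far as we know, it has remained open since then whether such hypotheses can be dropped.

The known counterexamples leave this question untouched. Those of Khuri \cite{Kh} are of degenerate hyperbolic or mixed type. The recent counterexample to smooth local isometric embedding \cite{OAI} uses curvature of both signs, and the non-negatively curved example of Nadirashvili and Yuan \cite{NaYu2} is only of class $C^{2,1}$. A given solution of \eqref{eq:MA} may fail to be smooth (see e.g.\ \cite{Wa}), but this does not prevent the choice of a better one. Our result is that a better one need not exist.

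\begin{thm}\label{thm:main}
There is a non-negative function $k\in C_c^\infty(\RR^3)$ such that \eqref{eq:MA} has no $C^\infty$ solution in any neighbourhood of the origin.
\end{thm}

\begin{rems}
Nothing is assumed about the size of $u$ or the rank of $D^2u(0)$. The function $k$ vanishes to infinite order at the origin, as it must by \cite{HoZu}. The theorem is about convex solutions, for which the equation is degenerate elliptic. We make no claim about solutions with indefinite Hessian, nor about other dimensions.
\end{rems}

\subsection{A simpler problem in a box}

Write $x=(y,z,t)$, and let $\nabla_\perp$ and $D^2_\perp$ refer to the variables $(y,z)$. Where $D_\perp^2u>0$, define the {\em slope}
$$\sigma=(\sigma_1,\sigma_2)=-(D_\perp^2u)^{-1}\nabla_\perp u_t,$$
and call {\em leaves} the integral curves of $(\sigma,1)$. The vector $\nabla_\perp u$ is constant on each leaf, and $(\sigma,1)$ spans the kernel of $D^2u$ wherever $\det D^2u=0$.

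Fix a smooth function $\chi\geq0$ on $\RR$ whose zero set is $[-1,1]$, and a function $\zeta\geq 0$ in $C_c^\infty((-1,1)^2)$ equal to $1$ on $[-\frac12,\frac12]^2$. For $a,\rho\in(0,1]$ and an integer $N\geq5$, set
\begin{equation}\label{eq:k}
k_{a,\rho}(x)=a\Big(y^2+\chi(z)+\chi(t)+\rho^N\zeta(z,t)\,\psi(y/\rho)\Big),\qquad \psi(y)=1-e^{-y^2}.
\end{equation}
This function vanishes exactly on the square $\Sigma=\{0\}\times[-1,1]^2$. For $h\in(0,1]$ and $M\geq1$, let $Q=[-h,h]\times[-2,2]^2$, and let $\cS(M,h)$ be the set of $u\in C^\infty(Q)$ such that
\begin{itemize}
\item[(S1)] $\|D^2u\|_{C^3(Q)}\leq M$, and $D^2_\perp u\geq M^{-1}\Id$ on $Q$;
\item[(S2)] $|\sigma_2|\leq \frac14$ and $|\partial_z\sigma_1|\geq M^{-1}$ on $Q$;
\item[(S3)] $\sigma_1(0,z_*,0)=0$ for some $z_*\in[-\frac14,\frac14]$.
\end{itemize}
For a solution, (S3) will force one leaf to run inside $\Sigma$, and (S2) makes this situation stable.

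\begin{thm}\label{thm:box}
Given $M\geq1$ and $N\geq5$, there is $a_0(M,N)\in(0,1]$ with the following property. If $0<a\leq a_0$, $h\in(0,1]$, and $\rho>0$ is small enough (depending on $M,N,a,h$), then $\det D^2u=k_{a,\rho}$ has no solution in $\cS(M,h)$.
\end{thm}

The link with \cite{BuSe} is the partial Legendre transform (see e.g.\ \cite{RSW,GuPh}). If $D_\perp^2u>0$ on a box, then $\Phi(x)=(\nabla_\perp u(x),t)$ is a diffeomorphism onto its image. Write its inverse as $(s,t)\mapsto(X(s,t),t)$, with $s\in\RR^2$ and $X=(Y,Z)$, and put $w(s,t)=s\cdot X-u(X,t)$. From now on $\nabla$, $\Div$ and $\partial^\alpha$ act on functions of $(s,t)$ in the variable $s$ only, and so does $D^2$. Then
$$\nabla w=X,\qquad A:=D^2w=(D^2_\perp u)^{-1},\qquad X_t=\sigma.$$
The leaves become the lines $s=\mathrm{const}$, and $\det D^2u=k$ becomes
\begin{equation}\label{eq:w}
w_{tt}+k(\nabla w,t)\det D^2w=0.
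\end{equation}
With $\kappa=k\cof A$ one has $\Div\kappa=(\det A)\nabla_\perp k$. So the linearization of \eqref{eq:w} is $\partial_t^2+\Div(\kappa\nabla\,\cdot\,)$. As in the toy problem of \cite{BuSe}, it is symmetric and is coercive in one direction only.

Let $I=(-1,1)$, $J=(-2,2)$, $B_r=\{|s|<r\}$, $\cC_r=B_r\times J$, and $\|f\|_{*,r}=\|f\|_{L^2(B_r;L^1(J))}$. The inequality that we need concerns tubes around one leaf.

\begin{prop}[local coercivity]\label{prop:coercive}
Let $K\geq0$ be a function and $\kappa$ a symmetric matrix field on $\RR^2\times J$, both of class $C^2$, with $|D^2K|\leq\Lambda$ and $\Lambda^{-1}K\,\Id\leq\kappa\leq\Lambda K\,\Id$. Let $V\in C^2_c(\RR^2\times J)$ and $f$ be vector-valued, with
\begin{equation}\label{eq:structure}
|V_{tt}+\Div(\kappa\nabla V)-f|\leq\Lambda\big(\sqrt K\,|\nabla V|+|V|\big).
\end{equation}
Put $E(r)=\int_{\cC_r}\big(|V_t|^2+K|\nabla V|^2\big)$. There are $\vartheta\in(0,1)$ and $C$, depending only on $\Lambda$, such that
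\begin{equation}\label{eq:coercive}
E(r)\leq\vartheta E(2r)+C\|V\|^2_{L^2(\cC_{2r})}+C\|f\|_{*,2r}^2\qquad\text{for all }r>0.
\end{equation}
\end{prop}

It will be applied to the derivatives of $w$ of order $m$. The term $C\|V\|^2$ is of the kind that smallness absorbs in \cite{BuSe}. Here $m$ is arbitrarily large, and this term is removed by compactness instead. This step uses the assumed smoothness of the solution. As $\rho\to0$, the resulting estimates produce a smooth solution of a linear limit problem, and we show that this problem has none.

Several ideas are borrowed. The combination of a priori estimates outside an exceptional set of exponents with a scaling limit follows the work of Barrett \cite{Ba} and Christ \cite{Ch} on worm domains. We also use Widman's hole-filling \cite{Wi} and Simon's proof of estimates by blow-up \cite{Si}. Obstructing a bounded class of solutions on a patch, and then letting patches accumulate on the boundary of a region where the Hessian must somewhere have corank one, is the scheme of \cite{OAI}, which builds on \cite{NaYu1}. The obstruction there comes from hyperbolic regions, which are absent here.

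\section{The problem in a box}

\subsection{Proof of Theorem \ref{thm:box}}

We argue by contradiction. Lemmas \ref{lem:leaves} and \ref{lem:rhs} allow us to apply \eqref{eq:coercive}. Together with the Liouville property of Proposition \ref{prop:liouville}, this gives the estimates of Proposition \ref{prop:apriori}, which contradict Proposition \ref{prop:singular}.

Take $a_0=\min(1,\epsilon_N/M^3)$, with $\epsilon_N$ from Proposition \ref{prop:singular}, and fix $a\leq a_0$ and $h$. Suppose that $\rho_n\to0$ and that $u_n\in\cS(M,h)$ solves $\det D^2u_n=k_n:=k_{a,\rho_n}$. Constants below never depend on $n$, and $n$ is always taken large enough.

Subtract an affine function so that $u_n$ and its gradient vanish at the point given by (S3). Then $u_n$ is bounded in $C^5(Q)$. Along a subsequence, fixed from now on, $u_n\to u_\infty$ in $C^4(Q)$. Also $k_n\to k_\infty=a(y^2+\chi(z)+\chi(t))$ in $C^4(Q)$. We denote by $\Phi_n,w_n,X_n,A_n$ the corresponding Legendre data, $n\leq\infty$, and often omit the index.

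\begin{lemma}\label{lem:leaves}
For $|t|\leq1$ we have $Y(0,t)=0$ and $|Z(0,t)|\leq\frac12$. On $\Phi(Q)\cap\{|t|\leq1\}$,
\begin{equation}\label{eq:twist}
|s|\leq C(|Y|+|Y_t|).
\end{equation}
If $\mathcal K$ is a compact subset of $\Phi_\infty(\operatorname{int}Q)$, then for $s\neq0$ and $\epsilon>0$
\begin{equation}\label{eq:sublevel}
\big|\{t\in[-1,1]:(s,t)\in\mathcal K,\ |Y(s,t)|\leq\epsilon\}\big|\leq C\epsilon/|s|.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:w}, $X_{tt}=-\nabla(k\det A)$. Hence $|X_{tt}|\leq C(k+|\nabla_\perp k|)\leq C|Y|$ as long as $|Z|,|t|\leq1$. At $(s,t)=(0,0)$ we have $Y=Y_t=0$. By Gronwall's lemma, $Y(0,\cdot)=0$ and $Z(0,\cdot)$ is affine as long as $|Z|,|t|\leq1$. Since $|z_*|,|\sigma_2|\leq\frac14$, the first claim follows.

Let $x=(X(s,t),t)$ and $x_0=(X(0,t),t)$. By (S1), $|x-x_0|$ is comparable to $|s|$. As $\sigma_1(x_0)=0$, (S2) gives
$$|Z(s,t)-Z(0,t)|\leq M|\sigma_1(0,Z(s,t),t)|\leq C(|Y_t|+|Y|).$$
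This proves \eqref{eq:twist}, which also passes to the limit $n=\infty$.

Next, $Y_{tt}=(\partial_t+\sigma\cdot\nabla_\perp)\sigma_1$ is a Lipschitz function of $x$ vanishing at $x_0$, so $|Y_{tt}|\leq C|s|$. To prove \eqref{eq:sublevel} we may assume that $\epsilon/|s|$ is small. If $t_0$ belongs to the set in question, then $|Y_t(s,t_0)|\geq c|s|$ by \eqref{eq:twist}. Hence $|Y_t(s,t)|\geq c|s|/2$ for $|t|\leq1$ and $|t-t_0|\leq c'$, with $c,c'>0$ fixed. The set therefore meets every interval of length $c'$ in measure at most $C\epsilon/|s|$.
\end{proof}

Let $\Gamma=\Phi_\infty(\Sigma)$. By \eqref{eq:twist}, every line $\{s\}\times J$ with $s\neq0$ meets $\Gamma$ in a finite set. Choose $\eta,\widetilde\eta\in C_c^\infty(\Phi_\infty(\operatorname{int}Q))$ with values in $[0,1]$, such that $\eta=1$ near $\Gamma$ and $\widetilde\eta=1$ near $\supp\eta$. Define on $\RR^2\times J$
$$v_n=\eta w_n,\qquad K_n=\widetilde\eta\,k_n(X_n,t)+1-\widetilde\eta,\qquad
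\kappa_n=\widetilde\eta\,k_n(X_n,t)\cof A_n+(1-\widetilde\eta)\Id.$$
Then $v_n$ is smooth and is bounded in $C^5$. Moreover $K_n\to K_\infty$ and $\kappa_n\to\kappa_\infty$ in $C^2$, the zero set of $K_\infty$ is $\Gamma$, and $\kappa_n$ is uniformly comparable to $K_n\Id$. We recall Glaeser's inequality: $|\nabla g|^2\leq2\|D^2g\|_\infty\,g$ for $g\geq0$ on $\RR^2$. Applied to the functions $e\cdot\kappa_ne$ with $e\in\RR^2$, it gives $|\nabla\kappa_n|\leq C\sqrt{K_n}$.

Fix an integer $m\geq N+1$, and let $V_n=(\partial^\alpha v_n)_{|\alpha|=m}$. For $|\alpha|=m$ define
$$\cL^\alpha[\kappa]v=\partial^\alpha v_{tt}
+\sum_{\beta\leq\alpha,\,|\beta|\leq2}\binom\alpha\beta\partial^\beta\kappa:D^2\partial^{\alpha-\beta}v
+\sum_{\beta\leq\alpha,\,|\beta|\leq1}\binom\alpha\beta\partial^\beta(\Div\kappa)\cdot\nabla\partial^{\alpha-\beta}v,$$
and put $f_n^\alpha=\cL^\alpha[\kappa_n]v_n$. The terms with $\beta=0$ add up to $\Div(\kappa\nabla\partial^\alpha v)$. So $V_n$ and $f_n$ satisfy the hypotheses of Proposition \ref{prop:coercive}, with $\Lambda$ depending on $m$ but not on $n$. Let $E_n(r)$ be the corresponding energy. For $\mu\in(0,\frac12)$ set $\delta_n=\rho_n^{N-m+1-\mu}$, which tends to infinity, and
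$$[V_n]=\sup_{r>0}r^{-\mu}\|V_n\|_{L^2(\cC_r)},\qquad
[V_n]_E=\sup_{r>0}r^{-\mu}E_n(r)^{1/2},\qquad
[f]_*=\sup_{r>0}r^{-\mu}\|f\|_{*,r}.$$
The first two quantities are finite because $V_n$ is smooth and has compact support. The next lemma is proved in Subsection \ref{sec:coercive}.

\begin{lemma}\label{lem:rhs}
We have $f_n=-S_n+R_n$, where
$$S_n^\alpha=a\rho_n^{N-m}\,\eta\,\zeta(Z_n,t)\,\psi^{(m)}(Y_n/\rho_n)\,(\nabla Y_n)^\alpha\det A_n,$$
$[S_n]_*\leq C\delta_n$, and $[R_n]_*=o([V_n]+\delta_n)$ as $n\to\infty$.
\end{lemma}

We now describe the limit operator. For $t\in\overline I$ put
$$\ell(t)=\nabla Y_\infty(0,t)=A_\infty(0,t)e_1,\qquad G(t)=a\cof A_\infty(0,t),\qquad \kappa_0(s,t)=(\ell(t)\cdot s)^2G(t),$$
and
$$L_0=\partial_t^2+\Div(\kappa_0\nabla\,\cdot\,).$$
The matrix $G$ is positive definite, $\ell_1>0$, and $|\ell|^2|G|\leq aM^3\leq\epsilon_N$. Differentiating \eqref{eq:twist} at $s=0$ gives $|s|\leq C(|\ell\cdot s|+|\ell'\cdot s|)$. Hence for $s\neq0$ the function $t\mapsto\ell(t)\cdot s$ has finitely many zeros. The operator $L_0$ is symmetric and commutes with dilations in $s$. Since $\kappa_0$ is quadratic in $s$, we have $\cL^\alpha[\kappa_0]=\partial^\alpha L_0$. The following two facts are proved in Subsection \ref{sec:model}.

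\begin{prop}\label{prop:liouville}
There is a countable set $\mathcal D\subset\RR$ with the following property. Let $W$ belong to $H^1(B_R\times I)$ for all $R$, vanish at $t=\pm1$, and solve $L_0W=0$. If $\nu\notin\mathcal D$ and $\|W\|_{L^2(B_R\times I)}\leq CR^\nu$ for all $R>0$, then $W=0$.
\end{prop}

\begin{prop}\label{prop:singular}
There is $\epsilon_N>0$, depending only on $N$, such that the following holds when $|\ell|^2|G|\leq\epsilon_N$. Let $b\in C(\overline I)$ be non-negative and not identically zero. Let $P$ be a polynomial in $s$ of degree at most $N$, with coefficients in $C(\overline I)$. Then there is no function $W$, continuous on $\RR^2\times\overline I$ together with all its derivatives in $s$, such that
$$L_0W=-b(t)\,\psi(\ell(t)\cdot s)+P,\qquad W(s,\pm1)=0,\qquad |W|\leq C(1+|s|)^{N+2}.$$
\end{prop}

The operator $L_0$ arises when we dilate $s$ and leave $t$ unchanged.

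\begin{lemma}\label{lem:blowup}
Let $r_n\to0$ and $\lambda_n>0$ be such that $[V_n]+[V_n]_E\leq C\lambda_n$. Let $P_n(\cdot,t)$ be the Taylor polynomial of degree $m-1$ of $v_n(\cdot,t)$ at $s=0$, and put
$$W_n(s,t)=\lambda_n^{-1}r_n^{1-\mu-m}(v_n-P_n)(r_ns,t),\qquad \widetilde f_n(s,t)=\lambda_n^{-1}r_n^{1-\mu}f_n(r_ns,t).$$
Along a subsequence, $\partial^\gamma W_n\to\partial^\gamma W$ in $L^2(\cC_R)$ for all $R$ and all $|\gamma|\leq m$. The limit vanishes for $|t|>1$ and satisfies
\begin{equation}\label{eq:growth}
\|\partial^\gamma W\|_{L^2(B_R;H^1_0(I))}\leq CR^{m-|\gamma|+\mu}\qquad(R>0,\ |\gamma|\leq m).
\end{equation}
Moreover $\widetilde f_n^\alpha\to\partial^\alpha L_0W$ in the sense of distributions on $\RR^2\times I$.
\end{lemma}

\begin{proof}
Put $\widetilde V_n=(\partial^\alpha W_n)_{|\alpha|=m}$, $\widetilde K_n(s,t)=r_n^{-2}K_n(r_ns,t)$ and $\widetilde\kappa_n(s,t)=r_n^{-2}\kappa_n(r_ns,t)$. By scaling, $\widetilde f_n^\alpha=\cL^\alpha[\widetilde\kappa_n]W_n$ and
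\begin{equation}\label{eq:scaled}
\int_{\cC_R}\big(|\widetilde V_n|^2+|\partial_t\widetilde V_n|^2+\widetilde K_n|\nabla\widetilde V_n|^2\big)\leq CR^{2\mu}\qquad(R>0).
\end{equation}
For $|t|\leq1$, $K_n$ and $\kappa_n$ vanish at $s=0$ together with their gradients, by Lemma \ref{lem:leaves}. Hence $\widetilde K_n\to a(\ell\cdot s)^2$ and $\widetilde\kappa_n\to\kappa_0$ locally uniformly on $\RR^2\times\overline I$, with two derivatives in $s$. For $1<|t|<2$ we have $K_\infty(0,t)>0$, so $\widetilde K_n\to\infty$ locally uniformly there.

Apply Lemma \ref{lem:compact} of the Appendix, with the exceptional set $\{|t|\leq1,\ \ell\cdot s=0\}\cup\{|t|=1\}$. Along a subsequence, $\widetilde V_n\to V$ in every $L^2(\cC_R)$. For $|t|>1$, \eqref{eq:scaled} shows that $V$ does not depend on $s$. Since $\mu<1$, letting $R\to\infty$ then gives $V=0$ there.

For $|\gamma|<m$, Taylor's formula reads
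\begin{equation}\label{eq:taylor}
\partial^\gamma W_n(s,t)=\sum_{|\beta|=m-|\gamma|}\frac{|\beta|}{\beta!}\,s^\beta\int_0^1(1-\theta)^{|\beta|-1}\widetilde V_n^{\gamma+\beta}(\theta s,t)\,d\theta.
\end{equation}
By \eqref{eq:scaled}, $\widetilde V_n(\theta s,t)$ and its derivative in $t$ have norm at most $C\theta^{\mu-1}R^\mu$ in $L^2(\cC_R)$. This is integrable in $\theta$. Minkowski's inequality and dominated convergence give the convergence of $\partial^\gamma W_n$ and the bound \eqref{eq:growth}. The last claim follows by moving the derivatives of $\widetilde V_n$ onto the test function, which involves at most two derivatives of $\widetilde\kappa_n$.
\end{proof}

\begin{prop}\label{prop:apriori}
For each $m\geq N+1$ there is $\mu\in(0,\frac12)$ such that $[V_n]+[V_n]_E\leq C\delta_n$.
\end{prop}

\begin{proof}
Choose $\mu$ such that $4^\mu\vartheta<1$ and $m+\mu\notin\mathcal D$. Multiply \eqref{eq:coercive} by $r^{-2\mu}$ and take the supremum. With Lemma \ref{lem:rhs}, this gives
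$$[V_n]_E\leq C([V_n]+[f_n]_*)\leq C([V_n]+\delta_n).$$
Suppose that $\lambda_n:=[V_n]$ satisfies $\lambda_n/\delta_n\to\infty$ along a subsequence. Then $[V_n]_E\leq C\lambda_n$ and $[f_n]_*=o(\lambda_n)$. The supremum defining $[V_n]$ is attained at some $r_n$, and these radii are bounded. We may assume that they converge.

If their limit is positive, apply Lemma \ref{lem:compact} to $V_n/\lambda_n$, with the exceptional set $\Gamma$. A subsequence converges in $L^2$, and its limit is not zero. But $v_n/\lambda_n\to0$ uniformly, so $V_n/\lambda_n\to0$ as distributions. This is a contradiction.

If $r_n\to0$, apply Lemma \ref{lem:blowup}. The derivatives of order $m$ of the limit $W$ have norm $1$ in $L^2(\cC_1)$, so $W\neq0$. Since $[\widetilde f_n]_*=[f_n]_*/\lambda_n\to0$, the distribution $L_0W$ is a polynomial in $s$ of degree less than $m$. Test it against $\phi(s/R)g(t)$, with $\phi\in C_c^\infty(\RR^2)$ and $g\in C_c^\infty(I)$. By \eqref{eq:growth} the result is $O(R^{m+1+\mu})$ as $R\to0$. On the other hand, it is a polynomial in $R$ of degree at most $m+1$. Hence $L_0W=0$. Proposition \ref{prop:liouville} with $\nu=m+\mu$ gives $W=0$, again a contradiction.
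\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:box}]
For each $m\geq N+1$, apply Lemma \ref{lem:blowup} with $r_n=\rho_n$ and $\lambda_n=\delta_n$, and take a diagonal subsequence. For every $m$, the functions $\widetilde V_n$ are the derivatives of order $m$ of the same function $\rho_n^{-N}v_n(\rho_ns,t)$. Let $W$ be the limit for $m=N+1$. All its derivatives in $s$ then belong to $L^2_{loc}(\RR^2;H^1_0(I))$. Those of order at least $N+1$ have norm $O(R^{1/2})$ on $B_R$ for $R\geq1$.

By Sobolev's embedding, $W$ and its derivatives in $s$ are continuous on $\RR^2\times\overline I$ and vanish at $t=\pm1$. The derivatives of order $N+1$ are $O((1+|s|)^{1/2})$. By \eqref{eq:taylor}, $W=O(|s|^{N+1})$ near $s=0$, and $|W|\leq C(1+|s|)^{N+2}$.

Now take $m=N+1$. By Lemma \ref{lem:rhs} and Proposition \ref{prop:apriori}, $[R_n]_*=o(\delta_n)$. So $R_n$ does not contribute to the limit of $\widetilde f_n$. Since $Y_n(\rho_ns,t)/\rho_n\to\ell(t)\cdot s$, we obtain
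$$\partial^\alpha L_0W=-b\,\psi^{(m)}(\ell\cdot s)\,\ell^\alpha=-\partial^\alpha\big(b\,\psi(\ell\cdot s)\big),\qquad
b(t)=a\,\zeta(Z_\infty(0,t),t)\det A_\infty(0,t).$$
Here $b\geq0$ and $b(0)>0$. Thus $P:=L_0W+b\,\psi(\ell\cdot s)$ is a polynomial in $s$ of degree at most $N$. When tested in $t$, $L_0W$ is $O(|s|^{N+1})$. So $P$ is the Taylor polynomial of $b\,\psi(\ell\cdot s)$, and its coefficients are continuous. This contradicts Proposition \ref{prop:singular}.
\end{proof}

\subsection{Proof of the local coercivity inequality \eqref{eq:coercive} and of Lemma \ref{lem:rhs}}\label{sec:coercive}

\subsubsection{The inequality \eqref{eq:coercive}}

Let $\phi\in C_c^\infty(B_{2r})$ satisfy $0\leq\phi\leq1$, $\phi=1$ on $B_r$, and $|\nabla\phi|\leq2/r$. Let $\mathcal A=B_{2r}\setminus B_r$, and let $\overline V(t)$ be the mean of $V(\cdot,t)$ over $\mathcal A$. Test \eqref{eq:structure} against $\varphi=\phi^2(V-\overline V)$:
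$$\int\phi^2\,V_t\cdot(V_t-\overline V_t)+\Lambda^{-1}\int\phi^2K|\nabla V|^2\leq I_1+I_2+I_3,$$
where
$$I_1=2\Lambda\int\phi K|\nabla V||\nabla\phi||V-\overline V|,\qquad
I_2=\Lambda\int\big(\sqrt K|\nabla V|+|V|\big)|\varphi|,\qquad
I_3=\int|f||\varphi|.$$
The first integral on the left is at least $\frac12\int\phi^2|V_t|^2-C\int_{\mathcal A\times J}|V_t|^2$. By Young's inequality,
$$I_1+I_2\leq\frac1{2\Lambda}\int\phi^2K|\nabla V|^2+C\|V\|^2_{L^2(\cC_{2r})}+\frac C{r^2}\int_{\mathcal A\times J}K|V-\overline V|^2.$$
By Glaeser's inequality, $\sqrt K$ is $\sqrt\Lambda$-Lipschitz in $s$. Fix $t$. If $K(0,t)\leq16\Lambda r^2$, then $K\leq Cr^2$ on $B_{2r}$, and the last term contributes at most $C\int_{\mathcal A}|V|^2$. Otherwise $\frac14K(0,t)\leq K\leq\frac94K(0,t)$ on $B_{2r}$, and Poincar\'e's inequality on $\mathcal A$ bounds the contribution by $C\int_{\mathcal A}K|\nabla V|^2$. Finally $\varphi$ vanishes at $t=\pm2$, so
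$$I_3\leq\|f\|_{*,2r}\|\varphi\|_{L^2(B_{2r};L^\infty(J))}\leq C\|f\|_{*,2r}E(2r)^{1/2}.$$
Altogether,
$$E(r)\leq C_*\big(E(2r)-E(r)\big)+\tfrac12E(2r)+C\|V\|^2_{L^2(\cC_{2r})}+C\|f\|^2_{*,2r}.$$
This is \eqref{eq:coercive}, with $\vartheta=(C_*+\frac12)/(C_*+1)$.\qed

\subsubsection{The term $S_n$}

The function $\psi^{(m)}$ decays rapidly. Decomposing dyadically in $|Y|/\rho$ and using \eqref{eq:sublevel}, we get
$$\int_J|S_n(s,t)|\,dt\leq C\rho^{N-m}\min(1,\rho/|s|).$$
Hence
$$\|S_n\|_{*,r}^2\leq C\rho^{2(N-m+1)}\min\big\{(r/\rho)^2,\ 1+\log_+(r/\rho)\big\}\leq C\rho^{2(N-m+1)}(r/\rho)^{2\mu}.$$
This means that $[S_n]_*\leq C\delta_n$.

\subsubsection{The term $R_n$}

On compact subsets of $\operatorname{int}Q\setminus\Sigma$, the functions $k_n$ are bounded below by a positive constant and are bounded in every $C^j$. By (S1) the equation is uniformly elliptic there, and Schauder estimates bound $u_n$ in every $C^j$. So $f_n$ and $S_n$ are uniformly bounded outside any fixed neighbourhood of $\Gamma$. It remains to estimate $R_n=f_n+S_n$ in the interior of $\{\eta=1\}$, where $v=w$ and $\kappa=k\cof A$.

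Apply $\partial^\alpha$ to \eqref{eq:w} and use the Fa\`a di Bruno formula. As $m\geq6$, each term has at most one factor that is a derivative of $w$ of order $m$ or more. The derivatives of $k(\nabla w,t)\det D^2w$ with respect to the arguments $D^2w$ and $\nabla w$ are $\kappa$ and $\Div\kappa$. So the terms with such a factor, together with $\partial^\alpha w_{tt}$, add up to $\cL^\alpha[\kappa]w$. Each remaining term is a constant multiple of an entry of
\begin{equation}\label{eq:term}
(D_\perp^jk)(X,t)\prod_{i=1}^{j+2}\partial^{\gamma_i}A,\qquad 0\leq j\leq m,\qquad\sum_i|\gamma_i|=m-j,\qquad|\gamma_i|\leq m-3.
\end{equation}
We have $|D_\perp^jk|\leq C(1+\rho^{N-j})$. Note also that $\rho^{N-m+1}\geq1$.

For $j=m$, the only contribution that is not $O(\rho^{N-m+1})$ is the one in which all derivatives of $k$ fall on $\psi(y/\rho)$. This contribution is $S^\alpha$.

Let $j<m$, fix $t$, and put $d=\min(m-j,m-3)$. The factors with $|\gamma_i|\leq3$ are bounded. In particular, if $d\leq3$ then \eqref{eq:term} is $O(\rho^{N-m+1})$. If $d\geq4$, the other factors are derivatives of the bounded tensor $D^5v$, of total order at most $d-3$. Moser's product inequality and the embedding $H^{1/2}(\RR^2)\subset L^4(\RR^2)$ then bound the $L^4$ norm of \eqref{eq:term} by
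$$C(1+\rho^{N-j})\big(1+\|v\|_{H^{d+5/2}}\big).$$
For $j\leq N$ this is at most $\epsilon\|v\|_{H^m}+C_\epsilon$ for any $\epsilon>0$, since $d+\frac52<m$. For $j>N$ we have $d=m-j$, and splitting the frequencies at $1/\rho$ gives
$$\rho^{N-j}\|v\|_{H^{m-j+5/2}}\leq C\rho^{N-5/2}\|v\|_{H^m}+C\rho^{N-m+5/2}\|v\|_{H^5}.$$
Integrating in $t$, we find for each $\epsilon>0$ and all large $n$
$$\|R_n\|_{L^2(J;L^4(\RR^2))}\leq\epsilon\|V_n\|_{L^2(\RR^2\times J)}+C_\epsilon\rho_n^{N-m+1}\leq C\epsilon[V_n]+C_\epsilon\rho_n^\mu\delta_n.$$
The supports are uniformly bounded, so $\|R_n\|_{*,r}\leq C\min(r,1)^{1/2}\|R_n\|_{L^2(J;L^4(\RR^2))}$. As $\mu<\frac12$, Lemma \ref{lem:rhs} follows.\qed

\subsection{The limit operator}\label{sec:model}

\subsubsection{Proof of Proposition \ref{prop:liouville}}

Consider all solutions of $L_0W=0$ that lie in $H^1(B_R\times I)$ for every $R$ and vanish at $t=\pm1$. Let $\mathcal H$ be the closure in $L^2(B_1\times I)$ of their restrictions, with complex scalars. The dilation $(TW)(s,t)=W(s/2,t)$ is a bounded operator on $\mathcal H$. We show that it is compact.

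Let $W$ be a real solution, and let $\omega=\phi(s)(\delta^2+|s|^2)^{-\epsilon/2}$, where $\phi\in C_c^\infty(B_1)$ is non-negative and equals $1$ on $B_{3/4}$. Then $|s||\nabla\omega|\leq\epsilon\omega+C$. Testing the equation against $\omega^2W$ gives
$$\int\Big((\omega W)_t^2+\kappa_0\nabla(\omega W)\cdot\nabla(\omega W)\Big)=\int W^2\,\kappa_0\nabla\omega\cdot\nabla\omega\leq C\epsilon^2\int(\omega W)^2+C\|W\|_{\mathcal H}^2.$$
For small $\epsilon>0$, Poincar\'e's inequality in $t$ absorbs the first term on the right. Letting $\delta\to0$, we obtain
$$\int_{B_{3/4}\times I}\Big(|s|^{-2\epsilon}W^2+W_t^2+(\ell\cdot s)^2|\nabla W|^2\Big)\leq C\|W\|^2_{\mathcal H}.$$
By Lemma \ref{lem:compact}, $T$ is compact, and so its spectrum is countable.

Let $\mathcal D$ be the set of $\nu$ such that the spectrum of $T_\nu=2^{\nu-1}T$ meets the unit circle. If $W$ is as in the statement, the functions $W_j=2^{j(\nu-1)}W(2^{-j}s,t)$, $j\in\ZZ$, are bounded in $\mathcal H$ and satisfy $W_{j+1}=T_\nu W_j$. For $\nu\notin\mathcal D$, split $\mathcal H$ by the spectral projections for the inside and the outside of the unit circle. The first component of $W_j$ vanishes because the orbit is bounded as $j\to-\infty$. The second vanishes because it is bounded as $j\to+\infty$. Hence $W=0$.\qed

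\subsubsection{Proof of Proposition \ref{prop:singular}}

Suppose that $W$ exists. By the equation, $W_{tt}$ and its derivatives in $s$ are continuous. We first represent $W$ by means of the diffusion generated by $L_0$.

Let $\mathsf B^0$ and $\mathsf B$ be independent Brownian motions in $\RR$ and $\RR^2$. Put $\mathsf T_\theta=t+\sqrt2\,\mathsf B^0_\theta$, and let $\tau$ be its exit time from $I$. For $\theta\leq\tau$, let the matrix $\mathsf M_\theta$ solve the linear equation
$$d\mathsf M=\big(\sqrt{2G}\,d\mathsf B+2G\ell\,d\theta\big)\,\ell^{T}\mathsf M,\qquad\mathsf M_0=\Id,$$
where $G$ and $\ell$ are evaluated at $\mathsf T_\theta$. Then $(\mathsf M_\theta s,\mathsf T_\theta)$ has generator $L_0$, and $\mathsf M$ does not depend on $s$.

The function $\Theta=(1+|s|^2)^{(N+3)/2}\cos t$ satisfies $L_0\Theta\leq(-1+C_N|\ell|^2|G|)\Theta$. Choose $\epsilon_N=1/(2C_N)$. Let $\tau_i$ be the minimum of $\tau$, of $i$, and of the first time at which $|\mathsf M_\theta s|\geq i$. By It\^o's formula,
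$$\EE\,\Theta(\mathsf M_{\tau_i}s,\mathsf T_{\tau_i})+\frac12\,\EE\int_0^{\tau_i}\Theta(\mathsf M_\theta s,\mathsf T_\theta)\,d\theta\leq\Theta(s,t).$$
Since $\cos t>\frac12$ on $I$, it follows that $\EE\int_0^\tau(1+|\mathsf M_\theta|)^{N+3}d\theta<\infty$. It also follows that the variables $W(\mathsf M_{\tau_i}s,\mathsf T_{\tau_i})$ are uniformly integrable. They tend to $0$ almost surely, so It\^o's formula for $W$ gives
$$W(s,t)=\EE\int_0^\tau b(\mathsf T_\theta)\,\psi(\xi_\theta\cdot s)\,d\theta-\EE\int_0^\tau P(\mathsf M_\theta s,\mathsf T_\theta)\,d\theta,\qquad\xi_\theta=\mathsf M_\theta^T\ell(\mathsf T_\theta).$$
Thus, for each $t\in I$, there is a finite positive measure $\pi_t$ on $\RR^2$ such that
\begin{equation}\label{eq:mixture}
W(s,t)=-\int e^{-(\xi\cdot s)^2}\,d\pi_t(\xi)+\big(\text{a polynomial in $s$ of degree at most }N\big).
\end{equation}

The integral in \eqref{eq:mixture} is the Fourier transform of the law of $\sqrt2\,\mathsf g\,\xi$, where $\mathsf g$ is a standard Gaussian variable and $\xi$ is independent of $\mathsf g$ and distributed according to $\pi_t$. A finite positive measure with smooth Fourier transform has finite moments of all orders. Hence so does $\pi_t$, and we may differentiate \eqref{eq:mixture} under the integral sign. For $2j>N$, the term of degree $2j$ in the Taylor expansion of $W(\cdot,t)$ is therefore $(-1)^{j+1}H_j/j!$, where
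$$H_j(s,t)=\int(\xi\cdot s)^{2j}\,d\pi_t(\xi).$$
As $L_0$ preserves homogeneity in $s$, the terms of degree $2j$ in the equation give
$$L_0H_j=-b\,(\ell\cdot s)^{2j},\qquad H_j(s,\pm1)=0.$$
Put $g(t)=H_j(e_1,t)=\int\xi_1^{2j}\,d\pi_t$. At $s=e_1$, since $\ell_1>0$ and $G>0$ on $\overline I$,
\begin{align*}
\Div(\kappa_0\nabla H_j)&=2j(2j-1)\,\ell_1^2\int\xi_1^{2j-2}\,G\xi\cdot\xi\,d\pi_t+4j\,\ell_1\int\xi_1^{2j-1}\,G\ell\cdot\xi\,d\pi_t\\
&\geq(cj^2-Cj)\int\xi_1^{2j-2}|\xi|^2\,d\pi_t\ \geq\ \frac{\pi^2}4\,g(t)
\end{align*}
for large $j$. So $g''+\frac{\pi^2}4g\leq-b\,\ell_1^{2j}$ and $g(\pm1)=0$. Multiplying by $\cos(\pi t/2)$ and integrating gives
$$0\leq-\int_Ib\,\ell_1^{2j}\cos(\pi t/2)\,dt<0,$$
which is absurd.\qed

\subsection{Appendix}

\begin{lemma}\label{lem:compact}
Let $J'$ be a bounded open interval and $R>0$. Let $\mathcal Z\subset\overline{B_R\times J'}$ be a compact set that meets each line $\{s\}\times\overline{J'}$, $s\neq0$, in a finite set. Suppose that
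\begin{itemize}
\item $g_n$ is bounded in $L^2(B_R;H^1_0(J'))$;
\item $\limsup_n\|\nabla g_n\|_{L^2(\mathcal K)}<\infty$ for each compact set $\mathcal K\subset(B_R\times J')\setminus\mathcal Z$;
\item $\sup_n\|g_n\|_{L^2(B_r\times J')}\to0$ as $r\to0$.
\end{itemize}
Then a subsequence of $g_n$ converges in $L^2(B_{R'}\times J')$ for every $R'<R$.
\end{lemma}

\begin{proof}
By Rellich's theorem, a subsequence converges in $L^2_{loc}$ on $(B_R\times J')\setminus\mathcal Z$. Fix $r>0$, and let $O_\delta$ be the $\delta$-neighbourhood of $\mathcal Z\cup(\overline{B_R}\times\partial J')$. By compactness, the length of $\{t:(s,t)\in O_\delta\}$ tends to $0$ with $\delta$, uniformly for $r\leq|s|\leq R'$. Since $\sup_t|g_n(s,t)|$ is bounded in $L^2(B_R)$, the norm of $g_n$ on $O_\delta\cap\{r\leq|s|\leq R'\}$ tends to $0$ with $\delta$, uniformly in $n$. The third hypothesis takes care of $B_r\times J'$.
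\end{proof}

\section{The local problem}

\subsection{Construction of the function $k$}

The function $k$ is a sum of {\em bumps} and {\em rings}, supported in pairwise disjoint closed balls that we call {\em sites}. The bumps will force the leaves of any solution to twist somewhere. The rings will then provide a box to which Theorem \ref{thm:box} applies.

Let $\beta(x)=\exp(-1/(1-|x|^2))$ for $|x|<1$, and $\beta=0$ elsewhere. A bump in the site $\overline B(x_0,r)$ is a function $\epsilon\beta((x-x_0)/r)$ with $\epsilon>0$.

To define a ring, consider a site $\overline B(x_0,8r)$, a unit vector $e$, and an integer $L\geq1$, and put $h=1/L$. Let $\cF(\phi)=(E_y(\phi),e,E_t(\phi))$ be direct orthonormal frames such that $E_t(\phi)$ describes the unit circle of $e^\perp$ at unit speed. Put
$$c(\phi)=x_0+4rE_t(\phi),\qquad\Psi_\phi(y,z,t)=c(\phi)+r\big(yE_y(\phi)+ze+tE_t(\phi)\big).$$
The box $\Psi_\phi([-2h,2h]\times[-3,3]^2)$ lies in the site. Seen from the axis $x_0+\RR e$, its points make an angle at most $\arctan(2h)<\pi/L$ with $E_t(\phi)$. So the $L$ boxes with $\phi\in(2\pi/L)\ZZ$ are disjoint. Fix a non-negative $\varpi\in C_c^\infty((-2,2)\times(-3,3)^2)$ equal to $1$ on $[-1,1]\times[-2,2]^2$. The ring with axis $e$ is the function supported in these $L$ boxes whose value at $\Psi_\phi(y,z,t)$ is
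$$\varpi(y/h,z,t)\,k_{a,\rho}(y,z,t).$$
For fixed $r$, $L$ and $N$, its $C^N$ norm is $O(a)$, uniformly in $\rho\in(0,1]$.

Let $(e^i)_{i\geq1}$ be dense in the unit sphere. We proceed by stages $j=1,2,\dots$. Let $\mathcal Y_j$ consist of the origin and the boundary spheres of the finitely many earlier sites. Choose $r_j\leq2^{-j}$ and finitely many new sites of radius $8r_j$, each with a label in $\{0,\dots,j\}$, such that
\begin{itemize}
\item the new sites are disjoint from one another, from the earlier sites, and from the origin;
\item each new site is within distance $2^{-j}$ of $\mathcal Y_j$;
\item each point of $\mathcal Y_j$ is within distance $2^{-j}$ of a new site of each label.
\end{itemize}
This is possible because every point of the compact set $\mathcal Y_j$ is a limit of points that are different from the origin and lie outside the earlier sites.

Put a bump of $C^j$ norm at most $2^{-j}$ in each new site with label $0$. Put a ring with axis $e^i$ in each new site with label $i\geq1$, choosing its parameters in the following order:
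\begin{itemize}
\item an integer $L_j\geq j/r_j$, and then $h_j=1/L_j$, $M_j=L_j$ and $N_j=j+5$;
\item $a_j\leq a_0(M_j,N_j)$, so small that the ring has $C^j$ norm at most $2^{-j}$ for all $\rho\in(0,1]$;
\item $\rho_j$ so small that the conclusion of Theorem \ref{thm:box} holds.
\end{itemize}
The sum $k$ of all bumps and rings converges in every $C^i$. It is non-negative and has compact support. It vanishes to infinite order at the origin and on the boundary of every site.

\subsection{Some properties of a smooth solution}

Suppose that $u$ is a smooth solution of \eqref{eq:MA} in an open neighbourhood $\Omega$ of the origin.

\subsubsection{First property: a point of rank two}

Some site $\mathcal B\subset\Omega$ carries a bump. By Stokes' theorem,
$$\int_{\partial\mathcal B}u_y\,du_z\wedge du_t=\int_{\mathcal B}\det D^2u>0.$$
So $D^2u$ has rank at least $2$ at some point $p\in\partial\mathcal B$. As $k(p)=0$, the rank is exactly $2$.

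\subsubsection{Second property: a point where the leaves twist}

\begin{lemma}\label{lem:twist}
There are a point $q\in\Omega$ on the boundary of a site, and direct orthonormal coordinates $(y,z,t)$, such that at $q$ we have $D_\perp^2u>0$, $\sigma=0$ and $\partial_z\sigma_1\neq0$.
\end{lemma}

\begin{proof}
Take first the $t$-axis along the kernel of $D^2u(p)$. By convexity $D_\perp^2u>0$ near $p$, and $\sigma(p)=0$. Perform the partial Legendre transform near $p$, and let $A_0$ be the value of $A$ at $p$. Regard $A$ and $A_t$ as vectors in the space of symmetric $2\times2$ matrices. They are proportional exactly when their exterior product $A\wedge A_t$ vanishes. By \eqref{eq:w},
\begin{equation}\label{eq:wedge}
\partial_t(A\wedge A_t)=-A\wedge D^2\big(k(X,t)\det A\big).
\end{equation}

The function $g(\lambda)=\int\beta(\lambda,0,t)\,dt$ satisfies $g'<0$ on $(0,1)$ and $g'(1)=0$. Fix $\lambda\in(0,1)$ with $g''(\lambda)>0$. Since $\beta$ is radial, the matrix
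$$\Xi=\int D^2_\perp\beta(\lambda,0,t)\,dt=\operatorname{diag}\big(g''(\lambda),\,g'(\lambda)/\lambda\big)$$
is indefinite. Hence $A_0\Xi A_0$ is not a multiple of $A_0$.

There are sites $\overline B(x_0,r)$ carrying bumps, with $x_0\to p$ and $r\to0$. In such a site $k=\epsilon\beta((x-x_0)/r)$, so
$$D^2\big(k(X,t)\det A\big)=\epsilon r^{-2}(\det A)\,A\,(D_\perp^2\beta)\big((x-x_0)/r\big)\,A+O(\epsilon/r).$$
Follow the leaf through $x_0+r(\lambda,0,0)$ in both directions until it reaches the boundary of the site. After rescaling the site to the unit ball, this arc converges to the chord $\{y=\lambda,\ z=0\}$, because $\sigma(p)=0$. By \eqref{eq:wedge}, the increment of $A\wedge A_t$ along the arc is
$$-\epsilon r^{-1}\big((\det A_0)\,A_0\wedge(A_0\Xi A_0)+o(1)\big).$$
It is not zero for small $r$. So $A_t$ is not a multiple of $A$ at one of the two endpoints, which we call $q$.

At $q$ we have $k=0$, and the kernel of $D^2u$ is spanned by $\mathbf n=(\sigma,1)$. Since $A_t=-A(\partial_{\mathbf n}D_\perp^2u)A$, the form $\partial_{\mathbf n}D^2u(q)$ is not a multiple of $D^2u(q)$. This statement does not depend on the coordinates.

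Now choose new coordinates with the $t$-axis along $\mathbf n$. Then $D_\perp^2u(q)>0$ and $\sigma(q)=0$. The function $u_{tt}\geq0$ vanishes at $q$, and hence so does its gradient. Thus $D^2u(q)$ and $\partial_tD^2u(q)$ both have the $t$-axis in their kernel, and $\partial_tD_\perp^2u(q)$ is not a multiple of $D^2_\perp u(q)$. Therefore
$$\nabla_\perp\sigma(q)=-(D_\perp^2u)^{-1}\partial_tD^2_\perp u\,(q)$$
is not a multiple of the identity. Some unit vector is not an eigenvector of this matrix. A rotation about the $t$-axis that makes it the direction of the $z$-axis gives $\partial_z\sigma_1(q)\neq0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $u$ be as above, and let $q$ and the frame $\cF^0=(E_y^0,E_z^0,E_t^0)$ be given by Lemma \ref{lem:twist}. Denote by $\sigma^\cF$ the slope of $u$ in the coordinates of a frame $\cF$. There are $c_0>0$ and neighbourhoods $\mathcal U$ of $q$ and $\mathcal V$ of $\cF^0$ such that, on $\mathcal U$ and in every frame $\cF\in\mathcal V$,
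\begin{equation}\label{eq:open}
D_\perp^2u\geq c_0\Id,\qquad|\sigma_2^\cF|\leq\tfrac14,\qquad|\partial_z\sigma_1^\cF|\geq c_0.
\end{equation}
We may assume that $u$ is bounded in $C^5(\mathcal U)$ and that $\sigma^\cF(x)$ is Lipschitz in $(x,\cF)$.

Fix $e=e^i$ close to $E_z^0$, and consider the frames $\cF(\phi)$ associated with this axis. Let $\phi_0$ be the angle for which $E_t(\phi_0)$ is the direction of the projection of $E_t^0$ on $e^\perp$. If $e$ is close enough to $E_z^0$, there is $\phi_1\in(0,\frac12)$ such that $\cF(\phi)\in\mathcal V$ for $|\phi-\phi_0|\leq2\phi_1$. At $q$, the vector $(\sigma^{\cF(\phi)},1)$ spans the kernel $\RR E_t^0$ of $D^2u$. Hence
$$\sigma_1^{\cF(\phi)}(q)=\frac{E_t^0\cdot E_y(\phi)}{E_t^0\cdot E_t(\phi)}=\pm\tan(\phi-\phi_0).$$

For every large $j$ there is a site of stage $j$, contained in $\mathcal U$ and within distance $2^{-j}$ of $q$, that carries a ring with axis $e$. The points $c(\phi)$ of this ring tend to $q$ uniformly as $j\to\infty$. So for large $j$ the uniformly Lipschitz function $\phi\mapsto\sigma_1^{\cF(\phi)}(c(\phi))$ changes sign on $[\phi_0-\phi_1,\phi_0+\phi_1]$. Consequently there is $\phi\in(2\pi/L_j)\ZZ$ such that $|\phi-\phi_0|\leq2\phi_1$ and
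$$\big|\sigma_1^{\cF(\phi)}(c(\phi))\big|\leq C/L_j,$$
with $C$ independent of $j$.

Put $\widetilde u=r_j^{-2}\,u\circ\Psi_\phi$. On $Q=[-h_j,h_j]\times[-2,2]^2$ it solves $\det D^2\widetilde u=k_{a_j,\rho_j}$, with $N=N_j$. Its slope is $\widetilde\sigma=\sigma^{\cF(\phi)}\circ\Psi_\phi$. By \eqref{eq:open}, on $Q$ we have
$$\|D^2\widetilde u\|_{C^3(Q)}\leq C,\qquad D_\perp^2\widetilde u\geq c_0\Id,\qquad|\widetilde\sigma_2|\leq\tfrac14,\qquad|\partial_z\widetilde\sigma_1|\geq c_0r_j.$$
Since $M_j\geq j/r_j$, conditions (S1) and (S2) hold for large $j$. Moreover $|\widetilde\sigma_1(0)|\leq C/L_j\leq Cr_j/j$. So $\widetilde\sigma_1(0,z_*,0)=0$ for some $z_*$ with $|z_*|\leq C/(c_0j)\leq\frac14$, which is (S3).

Thus $\widetilde u\in\cS(M_j,h_j)$. This contradicts the choice of $a_j$ and $\rho_j$, and Theorem \ref{thm:main} is proved.\qed

\end{document}
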